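\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\cl}{cl}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Regular models and component groups of $X_0(N)$ at $2$ and $3$}
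\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1990 Edixhoven resolved the singularities of the modular curve $X_0(N)$ over $\Z[1/6]$. We treat the two remaining primes, where the singularities can be wild quotient singularities, and so determine the minimal regular model of $X_0(N)$ over $\Z$ whenever the genus is positive. The proof compares each singularity with an explicit quotient of $\PP^1\times\PP^1$ in characteristic $p$. Traces show that the two quotients have the same differents, and the adjunction formula for the dualizing sheaf then transfers regularity from one to the other. We deduce a closed formula for the order of the component group of the N\'eron model of $J_0(N)$ at $2$ and $3$. We also prove that this group is Eisenstein, which extends the theorem of Ribet and Edixhoven to all levels and all primes.
\end{abstract}

\maketitle

\section{Introduction}

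Let $N$ be a positive integer and let $X_0(N)$ be the coarse modular curve over $\Z$ of Deligne--Rapoport \cite{DR} and Katz--Mazur \cite{KM}. Fix a prime $p$ and write $N=p^nM$ with $p\nmid M$. The scheme $X_0(N)$ is normal, but it is in general singular at those points of characteristic $p$ which have automorphisms other than $\pm1$. These singularities were resolved by Deligne and Rapoport for $n=1$, and by Edixhoven \cite{EdRes} for all $n$ when $p\ge5$. In this paper we deal with what is left, namely
\[
p\in\{2,3\}\quad\text{and}\quad n\ge2 .
\]

Theorem \ref{resolution} describes the minimal resolution in these cases, and Theorem \ref{minimal} describes the minimal regular model. There are two consequences for the group $\Phi_p(N)$ of geometric connected components of the fiber at $p$ of the N\'eron model of $J_0(N)$. Let $\psi$ be the index of $\Gamma_0(M)$ in $\mathrm{SL}_2(\Z)$, and let $\varepsilon_2$ and $\varepsilon_3$ be the numbers of roots in $\Z/M\Z$ of $t^2+1$ and of $t^2+t+1$. We show in Theorem \ref{order} that
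\begin{equation}\label{orderformula}
\#\Phi_p(N)=\kappa\left(\frac{(p-1)\psi}{12}\right)^{n}\left(\frac{p+1}{p-1}\right)^{n-1}p^{\lfloor (n-1)^2/2\rfloor},
\qquad
\kappa=\begin{cases}2^{\varepsilon_2}3^{\varepsilon_3}&M>1,\\ 48&M=1,\ p=2,\\ 18&M=1,\ p=3.\end{cases}
\end{equation}
In Theorem \ref{eisenstein} we show that $\Phi_p(N)$ is \emph{Eisenstein}: for every prime $\ell\nmid N$, the Hecke operator $T_\ell$ acts on it as $\ell+1$. This was proved by Ribet \cite[Theorem 3.12]{Ribet} for $n=1$ and by Edixhoven \cite{EdEis} for $p\ge5$, so it now holds for all $N$ and $p$.

Regular models are the starting point for intersection theory on modular curves, and the Eisenstein property is what allows component groups to be ignored in the study of irreducible Galois representations, as in \cite{Ribet}. The lack of models at $2$ and $3$ is a recognized obstacle. For instance, Dolce and Mercuri \cite[\S1.1]{DM} compute the intersection matrices of $X_0(N)$ for $N$ prime to $6$, and give this lack as the reason for their hypothesis. By work of Raynaud \cite{Raynaud} and of \v{C}esnavi\v{c}ius, Neururer and Saha \cite{CNS}, the singularities at $2$ and $3$ are known to be rational in many cases, but this does not determine their resolutions.

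For $p\ge5$ the singularities are tame cyclic quotients, for which there is a general theory \cite[\S2]{CES}. For $p\le3$ one meets quotients of regular local rings of mixed characteristic by $\Z/p\Z$, by $S_3$ and by $A_4$. The closest earlier results on such wild quotients are those of Artin \cite{Artin} and Lorenzini \cite{Lor} in equal characteristic, and those of Obus and Wewers \cite{OW} on quotients of smooth curves by the Galois group of a ramified extension of the base. The graphs that we find for $\Z/p\Z$ already occur in \cite{Artin} and \cite{Lor}. The strategy of replacing a wild singularity by one on an explicit rational surface is used in \cite{OW}, where deformation theory provides a formal isomorphism between the two. These results do not apply directly here, since our groups act trivially on the base and our closed fibers have arbitrarily many branches through the fixed point.

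The idea of the proof is as follows. A singularity of $X_0(N)$ has the form $A^G$, where $A=W[[x,y]]/(F)$ and $W$ is the ring of Witt vectors of $k=\ov{\F}_p$. The group $G$ also acts on $A_0=k[[x,y]]$, by affine substitutions in $1/x$ and $1/y$, and $A_0^G$ can be resolved by hand. The exceptional curves of this resolution come from monomial valuations, which make sense on $A$ as well and so define a \emph{normal} model of $A^G$. We do not compute any ring of invariants in mixed characteristic. Instead we use the fact that regularity of a normal surface along a rational curve can be read off from the degree of its dualizing sheaf. By duality for the quotient map, this degree is controlled by differents. Differents are computed by traces, and the relevant traces on $A$ and $A_0$ have the same valuations because $p$ vanishes to high order in $A$.

We collect the facts we need about normal surfaces in \S\ref{surfaces} and prove the comparison result in \S\ref{comparison}. These two sections do not involve modular curves. In \S\ref{supersingular} we make the group actions at supersingular points explicit, and in \S\ref{minres} we resolve the quotients. The minimal regular model is found in \S\ref{minmodel}, and component groups are studied in \S\ref{components}.

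\tableofcontents

\section{Normal surfaces}\label{surfaces}

Throughout, $k=\ov{\F}_p$ and $W=W(k)$. Let $B$ be a complete normal noetherian local domain of dimension $2$ with residue field $k$. By a \emph{model} of $B$ we mean a normal integral scheme $Z$ with a proper birational morphism to $\Spec B$. The components of dimension one of the closed fiber are the \emph{exceptional curves}. By Zariski's main theorem, a model is determined by the valuations of $\Frac B$ attached to its exceptional curves. Every model has a minimal resolution \cite{Lipman}. We write $K_Z$ for a Weil divisor representing the dualizing sheaf of $Z$.

We use Mumford's intersection numbers \cite{Mumford}. If $\rho:Z'\to Z$ is a resolution and $D$ is a Weil divisor on $Z$, then $\rho^*D$ is the unique $\Q$-divisor which has pushforward $D$ and is orthogonal to the curves contracted by $\rho$. For an exceptional curve $\Gamma$ one sets $D\cdot\Gamma=\rho^*D\cdot\rho^*\Gamma$. The projection formula holds for finite morphisms. The same definitions apply to vertical curves on a normal proper flat curve over $W$.

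The following form of the adjunction formula is well known (compare \cite{Sakai}). It will be our test for regularity.

\begin{lemma}\label{adjunction}
Let $\Gamma$ be an exceptional curve on a model $Z$. Then $(K_Z+\Gamma)\cdot\Gamma\ge-2$. Equality holds if and only if $\Gamma\simeq\PP^1_k$ and $Z$ is regular at every point of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\rho:Z'\to Z$ be the minimal resolution and let $\Gamma'$ be the strict transform of $\Gamma$. Write $\rho^*K_Z=K_{Z'}+\Delta$ and $\rho^*\Gamma=\Gamma'+\Theta$. The curves contracted by $\rho$ have negative definite intersection matrix, and both $K_{Z'}$ and $\Gamma'$ have nonnegative degree on them. Hence $\Delta$ and $\Theta$ are effective, and the support of $\Theta$ contains the whole fiber of $\rho$ over every singular point of $Z$ on $\Gamma$. The lemma now follows from
\[
(K_Z+\Gamma)\cdot\Gamma=2p_a(\Gamma')-2+(\Delta+\Theta)\cdot\Gamma'.\qedhere
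\]
\end{proof}

Call a Weil divisor on $\Spec B$ \emph{numerically Cartier} if its Mumford pullback to a regular model has integer coefficients. This does not depend on the regular model. Let $\Phi(B)$ be the group of Weil divisors modulo the numerically Cartier ones. Taking the degrees of a strict transform on the exceptional curves embeds $\Phi(B)$ in the cokernel of the intersection matrix of the minimal resolution.

\begin{lemma}\label{localgroups}
A finite surjective morphism $\pi:\Spec B'\to\Spec B$ induces maps $\pi^*:\Phi(B)\to\Phi(B')$ and $\pi_*:\Phi(B')\to\Phi(B)$ with $\pi_*\pi^*=\deg\pi$. An automorphism of $B$ which preserves each exceptional curve of the minimal resolution acts trivially on $\Phi(B)$.
\end{lemma}

\begin{proof}
Extend $\pi$ to a proper morphism between regular models. Pullback and pushforward along this morphism preserve integrality of divisors. By the projection formula, they also preserve orthogonality to all exceptional curves. This gives the first assertion. The second follows from the embedding just described.
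\end{proof}

\section{Comparison with equal characteristic}\label{comparison}

Put $S=W[[x,y]]$. Fix $F\in S$ whose constant term is $p$ times a unit, and whose reduction $f$ modulo $p$ is a nonzero element of $(x,y)^2$. Then
\[
A=S/(F)\qquad\text{and}\qquad A_0=S/(p)
\]
are both regular local rings with parameters $x,y$. Let $G$ be a finite group of $W$-algebra automorphisms of $S$ preserving the ideal $(F)$. We assume that $G$ acts freely on the punctured spectra of $A$ and of $A_0$, and we write $\Tr=\sum_{\sigma\in G}\sigma$.

Let $\nu$ be a $G$-invariant discrete valuation of $\Frac A$ with value group $\Z$. Denote by $e(\nu)$ and $d(\nu)$ its ramification index and different exponent over $\Frac A^G$, and set
\[
\delta(\nu)=\min_{h\ne0}\bigl(\nu(\Tr h)-\nu(h)\bigr)\ge0 .
\]
It makes no difference whether $h$ runs through $A$ or $\Frac A$, since denominators can be taken invariant. The trace maps the $i$-th power of the maximal ideal of the valuation ring onto the $\lfloor(i+d)/e\rfloor$-th power of the maximal ideal below \cite[III, Proposition 7]{Serre}. Therefore
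\begin{equation}\label{different}
d(\nu)=\delta(\nu)+e(\nu)-1 .
\end{equation}
The residue field extension need not be separable here. We use the same notation for $A_0$.

A \emph{weighting} is a tuple $(s,t;a,b)$, where $s,t$ generate the ideal $(x,y)$ of $S$ and $a,b$ are coprime positive integers. It defines monomial valuations $\nu$ on $A$ and $\nu_0$ on $A_0$, both giving $s$ and $t$ the values $a$ and $b$. For an integer $c>0$, let $w_c$ be the monomial valuation on $S$ giving $s,t,p$ the values $a,b,c$.

Call an element of $S=W[[s,t]]$ a \emph{Teichm\"uller series} if all its coefficients are Teichm\"uller representatives. Every element of $A$ or of $A_0$ is the image of such a series, and $\nu$, $\nu_0$ and $w_c$ all agree on such series. Each $h\in S$ is uniquely of the form
\begin{equation}\label{split}
h=h'+ph''\quad\text{with $h'$ a Teichm\"uller series,}
\end{equation}
and $w_c(h)=\min(w_c(h'),c+w_c(h''))$. It follows that $\nu_0$ is $G$-invariant if $w_c$ is. Conversely, applying (\ref{split}) to $\sigma s$ and $\sigma t$ shows that if $\nu_0$ is $G$-invariant then so is $w_c$ for $c=\max(a,b)$.

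\begin{definition}\label{good}
A weighting is \emph{good} if there is an integer $c>0$ such that $w_c$ is $G$-invariant and
\[
\nu_0(f)>\max\bigl(a,\ b,\ c+\delta(\nu_0)\bigr).
\]
\end{definition}

\begin{lemma}\label{traces}
For a good weighting, $\nu$ is $G$-invariant, $e(\nu)=e(\nu_0)$ and $d(\nu)=d(\nu_0)$. Moreover $\nu(h)=\nu_0(h)$ for every $h\in S$ whose image in $A_0$ is a regular parameter.
\end{lemma}

\begin{proof}
Write $w=w_c$ and $\eta=\nu_0(f)-c$, so that $\eta>\delta(\nu_0)\ge0$. In the decomposition (\ref{split}) of $F$ the element $F''$ is a unit, so $\nu(p)=\nu_0(f)=c+\eta$. A regular parameter $h$ has $\nu_0(h)\le\max(a,b)<\nu(p)$, and so (\ref{split}) gives the last assertion.

Since $\nu(p)>c$, we have $\nu\ge w$ on $S$. Hence $\nu(ph'')\ge w(h)+\eta$ for every $h\in S$, whereas $\nu(h')=\nu_0(h)$. This proves:
\begin{equation}\label{agree}
\text{if one of $\nu(h)$, $\nu_0(h)$ is less than $w(h)+\eta$, then $\nu(h)=\nu_0(h)$.}
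\end{equation}
Taking $h=\sigma s$ and $h=\sigma t$, we see that $\nu$ is $G$-invariant.

If $h\ne0$ is a Teichm\"uller series, then $\nu(h)=\nu_0(h)=w(h)\le w(\Tr h)$. By (\ref{agree}), the numbers $\nu(\Tr h)-\nu(h)$ and $\nu_0(\Tr h)-\nu_0(h)$ are equal as soon as one of them is less than $\eta$. Thus $\delta(\nu)=\delta(\nu_0)=:\delta$, and a single Teichm\"uller series $\theta$ attains both minima.

Let $g$ be a Teichm\"uller series whose image in $A_0$ is nonzero and invariant. Then
\[
\nu_0(\Tr(\theta g))=\nu_0(g)+\nu_0(\Tr\theta)=w(\theta g)+\delta<w(\Tr(\theta g))+\eta .
\]
By (\ref{agree}), the invariant element $\Tr(\theta g)/\Tr\theta$ of $\Frac A$ has valuation $\nu_0(g)$. The same argument applies with $A$ and $A_0$ interchanged. So the two fields of invariants have the same value group, that is, $e(\nu)=e(\nu_0)$. The differents agree by (\ref{different}).
\end{proof}

\begin{proposition}\label{transfer}
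Let $Z_0$ be a regular model of $A_0^G$ whose exceptional curves are $r\ge1$ projective lines. Suppose that they correspond to the restrictions of the valuations $\nu_{0,1},\dots,\nu_{0,r}$ attached to good weightings $(s_i,t_i;a_i,b_i)$. Then $A^G$ has a regular model $Z$ whose exceptional curves correspond to the restrictions of $\nu_1,\dots,\nu_r$. These curves are projective lines, and they have the same intersection matrix as those of $Z_0$.
\end{proposition}

\begin{proof}
The ideal $I_i=(s_i^{b_i},t_i^{a_i})$ of $A$ has $\nu_i$ as its only Rees valuation. Its integral closure is $\{\nu_i\ge a_ib_i\}$, which is $G$-stable. By the last assertion of Lemma \ref{traces}, we have $\nu_j(I_i)=\nu_{0,j}(I_i)$ for all $i,j$. In particular the $\nu_i$ are distinct: the equality $\nu_j(I_i)=a_ib_i$ implies $\nu_{0,j}\ge\nu_{0,i}$, so $\nu_i=\nu_j$ would give $\nu_{0,i}=\nu_{0,j}$.

Let $Y$ be the normalized blowup of $I_1\cdots I_r$. It carries an action of $G$, and has exceptional curves $\Gamma_1,\dots,\Gamma_r$ with valuations $\nu_1,\dots,\nu_r$. The function $s_i^{b_i}/t_i^{a_i}$ is a morphism $Y\to\PP^1$ which has degree one on $\Gamma_i$ and is constant on the other $\Gamma_j$. This gives the first of the formulas
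\begin{equation}\label{upstairs}
\Bigl(\sum_l\nu_l(I_i)\Gamma_l\Bigr)\cdot\Gamma_j=\begin{cases}-1&j=i,\\0&j\ne i,\end{cases}
\qquad\qquad K_Y=\sum_l(a_l+b_l-1)\Gamma_l ,
\end{equation}
and the second is the usual formula for the discrepancy of a monomial valuation. The same construction for $A_0$ gives a model $Y_0$. By (\ref{upstairs}), the numbers $\Gamma_i\cdot\Gamma_j$ and $K_Y\cdot\Gamma_j$ equal their counterparts on $Y_0$.

Let $\pi:Y\to Z=Y/G$ be the quotient, and put $\ov\Gamma_i=\pi(\Gamma_i)$. Then $\pi^*\ov\Gamma_i=e(\nu_i)\Gamma_i$. The map $\pi$ is \'etale away from the exceptional curves, so duality for $\pi$ gives $K_Y\sim\pi^*K_Z+\sum d(\nu_l)\Gamma_l$. Hence
\begin{align*}
\#G\cdot(\ov\Gamma_i\cdot\ov\Gamma_j)&=e(\nu_i)e(\nu_j)\,\Gamma_i\cdot\Gamma_j,\\
\#G\cdot(K_Z\cdot\ov\Gamma_j)&=e(\nu_j)\Bigl(K_Y-\sum_l d(\nu_l)\Gamma_l\Bigr)\cdot\Gamma_j .
\end{align*}
The same formulas hold for $Y_0/G$, which is $Z_0$ because it has the same exceptional valuations. By Lemma \ref{traces} the right sides agree in the two cases. Thus $Z$ and $Z_0$ have the same intersection matrix, and $(K_Z+\ov\Gamma_j)\cdot\ov\Gamma_j=-2$ for all $j$. We conclude by Lemma \ref{adjunction}.
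\end{proof}

\section{Supersingular points}\label{supersingular}

From now on $p\in\{2,3\}$ and $N=p^nM$ with $p\nmid M$ and $n\ge1$. Put $X=X_0(N)_W$. Minimal resolutions and minimal regular models commute with the base change $\Z_{(p)}\to W$, so nothing is lost by working over $W$.

We recall the structure of $X$ from \cite[6.6.1, 13.4.7]{KM} and \cite[\S1]{EdRes}. The closed fiber has irreducible components $C_0,\dots,C_n$, each isomorphic to $X_0(M)_k$. The multiplicity of $C_a$ is $m_a=\varphi(p^{\min(a,n-a)})$, where $\varphi$ is Euler's function. For $a\ge n/2$, the cyclic $p^n$-isogeny along $C_a$ is $p^{n-a}$ times the $(2a-n)$-fold Frobenius, and along $C_{n-a}$ it is the dual of such an isogeny. All the components pass through all the supersingular points, and they meet nowhere else. The scheme $X$ is regular along the cusps and at the points with automorphism group $\{\pm1\}$; see also \cite[\S6]{Ces}.

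Over $k$ there is a unique supersingular elliptic curve $E$, and it is the only elliptic curve with automorphisms other than $\pm1$. The group $\ov G=\Aut(E)/\{\pm1\}$ is $A_4$ for $p=2$ and $S_3$ for $p=3$. A supersingular point $\xi$ of $X$ is a $\ov G$-orbit of cyclic subgroups of order $M$ in $E$. Let $G_\xi$ be the stabilizer of one of them. Then
\[
\widehat{\mathcal O}_{X,\xi}=A^{G_\xi},
\]
where $A$ is the deformation ring of $E$ with its unique $\Gamma_0(p^n)$-structure. The ring $A$ is regular and $W$-flat. Since $\#\ov G=12/(p-1)$, counting orbits gives
\begin{equation}\label{mass}
\varpi:=\sum_\xi\frac1{\#G_\xi}=\frac{(p-1)\psi}{12}.
\end{equation}

\begin{lemma}\label{count}
If $M=1$, there is one supersingular point, and $G_\xi=\ov G$. If $M>1$, every $G_\xi$ has order at most $3$. The numbers of points with $\#G_\xi=2$ and with $\#G_\xi=3$ are then $\varepsilon_2/2$ and $\varepsilon_3$ for $p=2$, and $\varepsilon_2$ and $\varepsilon_3/2$ for $p=3$.
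\end{lemma}

\begin{proof}
The first assertion is clear. Let $\ell$ be a prime dividing $M$. If $\#G_\xi>3$, the preimage of $G_\xi$ in $\Aut(E)$ contains the quaternion group of order $8$ when $p=2$, and is nonabelian of order $12$ when $p=3$. For $\ell$ odd this group has order prime to $\ell$ and acts faithfully on $E[\ell]$, so it preserves no line. For $\ell=2$ an automorphism of order $3$ preserves no line. Hence $\#G_\xi\le3$.

A subgroup $H\subset\ov G$ of order $2$ or $3$ gives a subring $\mathcal O\simeq\Z[\sqrt{-1}]$ or $\Z[\omega]$ of $\mathrm{End}(E)$, where $\omega$ is a primitive cube root of unity. The module $E[M]$ is free of rank one over $\mathcal O/M$, so $H$ fixes exactly $\varepsilon_{\#H}$ cyclic subgroups of order $M$. The number of orbits with stabilizer conjugate to $H$ is obtained by dividing by the index of $H$ in its normalizer. This index is $2$ if $\#H=p$ and $1$ otherwise.
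\end{proof}

We next choose coordinates on $A$. If $p=2$, give $E$ a full level $3$ structure, and let $x$ be the parameter of the Hesse cubic $X_0^3+X_1^3+X_2^3=3xX_0X_1X_2$. The deformation ring of $E$ is $W[[x]]$, and the action of $\ov G$ is generated by $x\mapsto\omega x$ and $x\mapsto(x+2)/(x-1)$. If $p=3$, give $E$ a full level $2$ structure, and let $x=\lambda+1$ with $\lambda$ the Legendre parameter. The deformation ring is again $W[[x]]$, and the action is generated by $x\mapsto3-x$ and $x\mapsto x/(x-1)$.

In both cases let $y\in A$ be the same parameter for the target of the universal $p^n$-isogeny, with the transported level structure. Then $\ov G$ acts on $y$ by the same substitutions as on $x$, except that for $p=2$ the Weil pairing $\omega$ is replaced by $\omega^{2^n}$. So $\ov G$ acts on $S=W[[x,y]]$, and the map $S\to A$ is equivariant.

By \cite[13.4.7]{KM}, the map $S\to A$ is surjective. As $p\equiv\pm1$ modulo the auxiliary level, the branch of $C_a$ has equation $h_a=0$ in $k[[x,y]]$, where
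\[
h_a=y-x^{p^{2a-n}}\quad(a\ge n/2),\qquad h_a=x-y^{p^{n-2a}}\quad(a<n/2).
\]
Thus $A=S/(F)$, where $F$ reduces modulo $p$ to
\begin{equation}\label{fiber}
f=\prod_{a=0}^nh_a^{m_a}.
\end{equation}
The number of factors is
\[
\mu=\sum_am_a=p^{\lfloor n/2\rfloor}+p^{\lfloor (n-1)/2\rfloor}.
\]
Since $A$ is regular and $\mu\ge2$, the constant term of $F$ is $p$ times a unit. It follows that $p\in\m_A^\mu$, and that $h_a$, viewed in $S$, generates the ideal of the branch of $C_a$ in $A$.

Put $u=1/x$ and $v=1/y$. The substitutions above show that $\ov G$ acts on $A_0=k[[x,y]]$ by
\begin{equation}\label{affine}
u\mapsto\zeta u+\alpha,\qquad v\mapsto\zeta^{p^n}v+\alpha^{p^n}.
\end{equation}
Here $\alpha$ and $\zeta\ne0$ run through $\F_4$ if $p=2$, and through $\F_3$ if $p=3$.

\begin{lemma}\label{free}
If $n\ge2$, then $\ov G$ acts freely on the punctured spectra of $A$ and $A_0$.
\end{lemma}

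\begin{proof}
We have $\mu\ge3$, so $p$ lies in the cube of the maximal ideal of either ring. Let $\sigma\ne1$. By (\ref{affine}), the initial forms of $\sigma x-x$ and $\sigma y-y$ are nonzero multiples of $x$ and $y$ if $\zeta\ne1$, and of $x^2$ and $y^2$ if $\zeta=1$. So these two elements generate an ideal of finite colength.
\end{proof}

\section{The minimal resolution}\label{minres}

We label each vertex of a resolution graph by minus the self-intersection of the curve. A chain is written $[b_1,\dots,b_r]$. The symbol $\langle b;\,\mathcal A_1,\mathcal A_2,\mathcal A_3\rangle$ denotes a vertex with label $b$, the \emph{node}, joined to the first vertex of each of three chains $\mathcal A_i$, the \emph{arms}. Let $\wt X\to X$ be the minimal resolution and let $\wt C_a$ be the strict transform of $C_a$. A superscript $-$, $+$ or $0$ marks the curve met by the $\wt C_a$ with $a<n/2$, with $a>n/2$, or with $a=n/2$. The mark $0$ is to be ignored for odd $n$.

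\begin{theorem}\label{resolution}
Suppose that $n\ge2$ and $N\ne4,8$. The singular points of $X$ are the supersingular points $\xi$ with $G_\xi\ne1$. The reduced fiber of $\wt X$ over such a point is a tree of projective lines with normal crossings, with the following graph.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l|c|c|c}
p&G_\xi&\text{graph}&\det&\theta^{\pm}&\theta^0\\\hline
2&\Z/3\Z,\ n\text{ even}&[3^{-,0,+}]&3&1/3&1/3\\
2&\Z/3\Z,\ n\text{ odd}&[2^-,2^+]&3&2/3&\\
2&\Z/2\Z&\langle2;[2^-],[2^+],[2^0]\rangle&4&1&1\\
2&A_4,\ n\text{ even}&\langle2;[4^-],[4^+],[2,2,2^0]\rangle&48&1/3&5/6\\
2&A_4,\ n\text{ odd}&\text{see (\ref{twonodes})}&48&2/3&\\\hline
3&\Z/2\Z&[2^{-,0,+}]&2&1/2&1/2\\
3&\Z/3\Z&\langle2;[2,2^-],[2,2^+],[3^0]\rangle&9&1&2/3\\
3&S_3&\langle2;[3^-],[3^+],[2,2^0]\rangle&18&1/2&5/6
\end{array}
\]
For $A_4$ and odd $n$ the graph has two nodes:
\begin{equation}\label{twonodes}
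\vcenter{\xymatrix@R=4pt@C=20pt{
2^{-}\ar@{-}[dr]&&&2^{+}\\
&3\ar@{-}[r]&3\ar@{-}[ur]\ar@{-}[dr]&\\
2^{-}\ar@{-}[ur]&&&2^{+}}}
\end{equation}
Here $\wt C_{(n-1)/2}$ and $\wt C_{(n+1)/2}$ meet the two lower ends, and the other $\wt C_a$ meet the two upper ends. In every case each $\wt C_a$ meets exactly one curve over $\xi$, with intersection number $1$.
\end{theorem}

The last three columns are computed from the graphs and are recorded for later use. If $-Q_\xi$ is the intersection matrix, they give $\det Q_\xi$ and the diagonal entries of $Q_\xi^{-1}$ at the marked vertices. The two excluded curves have genus zero.

Write $G=G_\xi$, and let $P$ be its Sylow $p$-subgroup, of order $q$. After conjugation in $\ov G$ we may suppose that $G$ consists of all the substitutions (\ref{affine}) with $\alpha=0$, or of all those with $\zeta=1$ and $\alpha\in\F_p$, or that $G=\ov G$. We first treat $A_0$.

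\begin{proposition}\label{equalchar}
The minimal resolution of $A_0^G$ is a tree of projective lines with normal crossings, whose unmarked graph is the one in Theorem \ref{resolution}. Its exceptional curves come from the following weightings.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
G&\text{weights of }(x,y)&\text{other weightings}\\\hline
q=1,\ p=3\text{ or }n\text{ even}&(1,1)&\\
q=1,\ p=2,\ n\text{ odd}&(1,2),(2,1)&\\
\Z/p\Z&(1,1);\ (j,p),(p,j)\text{ for }0<j<p&(x,y-x;1,2)\\
S_3&(1,1),(1,3),(3,1)&(x,y-x;1,b),\ b=2,5\\
A_4,\ n\text{ even}&(1,1),(1,4),(4,1)&(x,y-x;1,b),\ b=2,4,10\\
A_4,\ n\text{ odd}&(1,2),(2,1),(1,8),(8,1)&(x,y-x^2;1,8),\ (y,x-y^2;1,8)
\end{array}
\]
\end{proposition}

\begin{proof}
If $q=1$, the action is linear, of type $\frac12(1,1)$, $\frac13(1,1)$ or $\frac13(1,2)$, and the result is classical. Suppose that $q>1$. View $A_0$ as the completed local ring of $\PP^1_u\times\PP^1_v$ at $(\infty,\infty)$, and set
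\[
U=u^q-u,\qquad V=v^q-v .
\]
The quotient $(\PP^1_u\times\PP^1_v)/P$ is the normalization of $\PP^1_U\times\PP^1_V$ in $k(u,v)^P$. So, by Stein factorization, we can resolve $A_0^P$ by finding a smooth projective surface with function field $k(u,v)^P$ on which $U$ and $V$ are morphisms. The exceptional curves are those along which both functions have poles. On a toric surface we label a boundary curve by the orders of pole of the two coordinates along it.

\smallskip
\emph{Case 1: $q=p$, or $q=4$ and $n$ is even.} Here $G$ acts on $u$ and $v$ in the same way. Put $z=v-u$. Then $k(u,v)^P=k(z,U)$ and $V=U+z^q-z$. Take the smooth toric surface with coordinates $(z,U)$ and rays
\[
(0,-1),\ (1,0),\ (1,1),\ \dots,\ (1,q),\ (0,1),\ (-1,0).
\]
On it $U$ is a morphism. The only point of indeterminacy of $V$ is the point where the curve $V=0$ crosses the boundary curve $\Gamma$ labeled $(1,q)$. The crossing is transversal and $V$ has a pole of order $q$ along $\Gamma$. So $q$ successive blowups along the strict transform of $V=0$ make $V$ a morphism, and $V$ has a pole along the first $q-1$ of the new curves. The common poles of $U$ and $V$ form the graph
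\begin{equation}\label{star}
\langle2;\,[\underbrace{2,\dots,2}_{q-1}],\ [\underbrace{2,\dots,2}_{q-1}],\ [q]\rangle
\end{equation}
with node $\Gamma$. The first arm resolves the cone spanned by $(1,q)$ and $(1,0)$. The second is its image under $u\leftrightarrow v$. The third resolves the cone spanned by $(1,q)$ and $(-1,0)$. This gives the graph when $G=P$.

Now let $G=\ov G$, and put $m=q-1$. The group $G/P=\F_q^\times$ acts by $(z,U)\mapsto(\zeta z,\zeta U)$, so it fixes $\Gamma$ pointwise. Contract the three arms of (\ref{star}). Then $\Gamma^2=-2+2m/q+1/q=-1/q$. In the quotient by $G/P$, the image of $\Gamma$ has self-intersection $-m/q$, and the only singular points along it are the images of the three contracted arms. They are given by the same cones as before, in the lattice $\Z^2+\Z\cdot\frac1m(1,1)$. The minimal regular subdivisions of the first and third cones are
\[
\tfrac1m(1,q),\ \tfrac1m(1,1),\ (1,0)
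\qquad\text{and}\qquad
\tfrac1m(1,q),\ \tfrac1m(0,m),\ \tfrac1m(-1,m-1),\ \dots,\ \tfrac1m(-m,0).
\]
So the new arms are $[q]$, $[q]$ and a chain of $m$ curves with label $2$. The node has self-intersection $-m/q-2/q-m/q=-2$, as required.

\smallskip
\emph{Case 2: $q=4$ and $n$ is odd.} Put $z=v+u^2$ and $z'=u+v^2$. These are $P$-invariant, and
\[
U=z^2+z',\qquad V=z'^2+z .
\]
Hence $k(u,v)^P=k(z,z')$. Take the smooth toric surface with coordinates $(z,z')$ and rays
\[
(-1,0),\ (0,1),\ (1,2),\ (1,1),\ (2,1),\ (1,0),\ (0,-1).
\]
The function $U$ has one point of indeterminacy, where $U=0$ crosses the curve $\Gamma$ labeled $(1,2)$. Two blowups remove it. In the coordinates $(z,U)$ the curve $\Gamma$ still has label $(1,2)$, and these blowups insert the rays $(1,1)$ and $(1,0)$. The same holds for $V$ and the curve $\Gamma'$ labeled $(2,1)$. The common poles of $U$ and $V$ are seven curves: the $(-2)$-curves $\Gamma$ and $\Gamma'$, a $(-3)$-curve joining them, and two further $(-2)$-curves attached to each of $\Gamma$ and $\Gamma'$.

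The group $G/P$ acts by $(z,z',U)\mapsto(\zeta^2z,\zeta z',\zeta U)$, so it fixes $\Gamma$ and $\Gamma'$ pointwise. Contract the other five curves. Then $\Gamma^2=-2+\frac12+\frac12+\frac13=-\frac23$, and the image of $\Gamma$ in the quotient by $G/P$ has self-intersection $-2$. In both coordinate systems $(z,z')$ and $(z,U)$, the lattice of the quotient is $\Z^2+\Z\cdot\frac13(2,1)$. The cone between $\Gamma$ and $\Gamma'$ is regular for this lattice. The other two cones along $\Gamma$ have minimal regular subdivisions
\[
\tfrac13(1,2),\ \tfrac13(-1,1),\ (-1,0)\quad\text{for }(z,z'),
\qquad
\tfrac13(1,2),\ \tfrac13(2,1),\ (1,0)\quad\text{for }(z,U).
\]
Each contributes one $(-2)$-curve, and the node has self-intersection $-2-\frac12-\frac12=-3$. By symmetry we obtain (\ref{twonodes}).

\smallskip
It remains to identify the valuations. A monomial valuation $\nu_0$ for which two toric coordinates have algebraically independent initial forms restricts to the toric valuation given by their orders of pole.

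In Case 1 we have $z=(x-y)/xy$. Weights proportional to $(j,q)$ on $(x,y)$, with $1\le j\le q$, give the ray $(1,j)$ for $(z,U)$. The weighting $(x,y-x;1,b)$ gives the ray $(2-b,q)$.

In Case 2 we have $z=(y-x^2)/x^2y$. The weightings $(x,y;1,2)$ and $(x,y-x^2;1,8)$ give the rays $(2,4)$ and $(-4,4)$ for $(z,z')$. The weighting $(x,y;1,8)$ gives the ray $(8,4)$ for $(z,U)$.

In each instance the initial forms are algebraically independent. The remaining curves are obtained by exchanging $x$ and $y$.
\end{proof}

\begin{lemma}\label{allgood}
If $n\ge2$ and $N\ne4,8$, all the weightings in Proposition \ref{equalchar} are good.
\end{lemma}

\begin{proof}
By (\ref{affine}) and the formulas for $z$, the group $G$ multiplies each coordinate occurring in these weightings by a unit of $A_0$. So $\nu_0$ is $G$-invariant. By symmetry we may suppose that the weighting is $(x,t;a,b)$ with $a\le b$. If $q=1$ then $\delta(\nu_0)=0$. If $q>1$ then $\sum_{\alpha\in\F_q}(u+\alpha)^{q-1}=-1$, so $\Tr(u^{q-1})$ is a nonzero constant. In either case
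\[
\delta(\nu_0)\le(q-1)a .
\]
Taking $c=b$, we see that it suffices to prove $\nu_0(f)>b+(q-1)a$.

We have $\mu>q$. Indeed $\mu\ge p+1$ because $n\ge2$, and if $q=4$ then $N=2^n$ with $n\ge4$, so $\mu\ge6$. Each of the $\mu$ factors of (\ref{fiber}) has valuation at least $a$. So we are done if one of them has valuation $b$. When $t=y$, the factor $y-x^{p^n}$ has this property, since $b\le p^na$ throughout the table. When $t=y-x^2$, or when $t=y-x$ and $n$ is even, $t$ is itself a factor.

There remains the case where $t=y-x$ and $n$ is odd. Then $q=p$, $a=1$ and $\nu_0(f)=\mu\ge2p$. For $b=2$ we have $2p>b+p-1$, as desired. For $b=5$ we have $p=3$. In this case $G$ acts on $x$ and $y$ by the same substitutions over $W$, so it preserves the ideal $(y-x)$ of $S$. Hence $w_1$ is $G$-invariant, and Definition \ref{good} holds with $c=1$ because $\mu\ge6>\max(5,1+2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolution}]
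The minimal resolution may be computed on completed local rings. By Lemmas \ref{free} and \ref{allgood}, Proposition \ref{transfer} applies to the resolution in Proposition \ref{equalchar}. It gives a regular model $Z=Y/G$ of $A^G$ whose exceptional curves are projective lines with the asserted intersection matrix. They have normal crossings because the graph is a tree. The resolution is minimal because no label is $1$.

To locate $\wt C_a$, we may suppose that $a\ge n/2$. If $h_a$ occurs as the second coordinate of a weighting in the table, take such a weighting $(x,h_a;1,b)$ with $b$ maximal. Otherwise take the weighting $(x,y;1,b)$ with $b$ maximal, and note that $b\le p^{2a-n}$. Call the chosen weighting the $i$-th one. In both cases $I_i=(x^b,h_a)$. Inspection of the table shows that $\nu_{0,j}(h_a)\le b\,\nu_{0,j}(x)$ for all $j$. By Lemma \ref{traces} it follows that $\nu_j(h_a)=\nu_j(I_i)$ for all $j$.

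By (\ref{upstairs}), the strict transform $C$ of $h_a=0$ on $Y$ therefore has $C\cdot\Gamma_i=1$ and $C\cdot\Gamma_j=0$ for $j\ne i$. The curve $C$ is $G$-stable and $\pi$ is \'etale at its generic point, so $\pi^*\wt C_a=C$. Thus $\wt C_a$ meets only $\ov\Gamma_i$, with intersection number $e(\nu_i)/\#G$. This is a positive integer which is at most $1$. The identification of the valuations in Proposition \ref{equalchar} shows that $\ov\Gamma_i$ is the curve indicated in the theorem.
\end{proof}

\section{The minimal regular model}\label{minmodel}

We keep the hypotheses of Theorem \ref{resolution}. Define a symmetric matrix $L=(L_{aa'})_{0\le a,a'\le n}$ as follows. For $a\ne a'$, put
\[
L_{aa'}=\begin{cases}p^{\min(|n-2a|,|n-2a'|)}&\text{if }(n-2a)(n-2a')>0,\\1&\text{otherwise.}\end{cases}
\]
On the diagonal, put $L_{00}=L_{nn}=-p^{n-1}$ and $L_{aa}=-2p^{|n-2a|}/(p-1)$ for $0<a<n$. Let $\theta_\xi(a,a')$ be the entry of $Q_\xi^{-1}$ indexed by the curves over $\xi$ which meet $\wt C_a$ and $\wt C_{a'}$.

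\begin{proposition}\label{matrix}
We have $C_a\cdot C_{a'}=\varpi L_{aa'}$ on $X$, and
\[
\wt C_a\cdot\wt C_{a'}=\varpi L_{aa'}-\sum_\xi\theta_\xi(a,a')
\]
on $\wt X$, the sum being over the singular points. The multiplicities of the exceptional curves in $\wt X_k$, divided by $p^{\lfloor(n-1)/2\rfloor}$ and listed in the order used in Theorem \ref{resolution}, are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|l|l}
p&G_\xi&n\text{ even}&n\text{ odd}\\\hline
2&\Z/3\Z&[1]&[1,1]\\
2&\Z/2\Z&\langle3;[2],[2],[2]\rangle&\langle2;[\frac32],[\frac32],[1]\rangle\\
2&A_4&\langle1;[\frac12],[\frac12],[1,1,1]\rangle&\text{all equal to }\frac12\\\hline
3&\Z/2\Z&[2]&[1]\\
3&\Z/3\Z&\langle4;[3,2],[3,2],[2]\rangle&\langle2;[\frac53,\frac43],[\frac53,\frac43],[\frac23]\rangle\\
3&S_3&\langle2;[1],[1],[2,2]\rangle&\langle1;[\frac23],[\frac23],[\frac23,\frac13]\rangle
\end{array}
\]
\end{proposition}

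\begin{proof}
For $a\ne a'$, the length of $A/(h_a,h_{a'})=k[[x,y]]/(h_a,h_{a'})$ is $L_{aa'}$. By Lemma \ref{free} and the projection formula, the point $\xi$ contributes $L_{aa'}/\#G_\xi$ to $C_a\cdot C_{a'}$. Now sum using (\ref{mass}). The diagonal entries follow from $C_a\cdot\sum_i m_iC_i=0$, using $\sum_{i\le a}m_i=p^a$ for $a\le n/2$. The formula on $\wt X$ follows from the definition of Mumford's pullback.

The multiplicities are the unique solution of the equations expressing that $\wt X_k$ has degree zero on each exceptional curve. To check the table, note that in the stated unit the $C_a$ with $a<n/2$ have total multiplicity $1$, as do those with $a>n/2$. Moreover $C_{n/2}$ has multiplicity $p-1$ for even $n$, and $C_{(n\pm1)/2}$ has multiplicity $1-1/p$ for odd $n$.
\end{proof}

\begin{theorem}\label{minimal}
Suppose that $n\ge2$ and that $X_0(N)$ has positive genus. The minimal regular model of $X_0(N)$ over $W$ is obtained from $\wt X$ by contracting exactly the following curves.
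\begin{enumerate}
\item If $M\ge5$, or if $M>1$ and $n$ is odd: none.
\item If $M\in\{3,4\}$ and $n$ is even: $\wt C_{n/2}$.
\item If $M=2$ and $n$ is even: $\wt C_{n/2}$ and the unique exceptional curve.
\item If $M=1$ and $n$ is even: $\wt C_{n/2}$, the arm which it meets, and the node. For $p=2$, also the two curves $\wt C_{n/2\pm1}$.
\item If $M=1$ and $n$ is odd: the two curves $\wt C_{(n\pm1)/2}$. For $p=2$, also the two exceptional curves which they meet.
\end{enumerate}
\end{theorem}

\begin{proof}
The hypothesis on the genus excludes $N=4,8,9,12,16,18$. By Lemma \ref{count} and Proposition \ref{matrix},
\[
-\wt C_{n/2}^2=\frac\psi6+\frac{\varepsilon_2}2+\frac{\varepsilon_3}3
\]
for even $n$, and this is $1$ exactly when $M\le4$. For the other components we have
\[
-\wt C_0^2=-\wt C_n^2=\varpi p^{n-1}+\sum_\xi\theta^\pm_\xi,
\qquad
-\wt C_a^2=\frac{\psi\,p^{|n-2a|}}6+\sum_\xi\theta^\pm_\xi\quad(0<a<n,\ a\ne n/2).
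\]
The first number exceeds $1$ for all the levels under consideration. The second exceeds $1$ if $M>1$. If $M=1$, it equals $1$ exactly when $|n-2a|=1$, or when $p=2$ and $|n-2a|=2$. All the curves of self-intersection $-1$ so found are projective lines, since $X_0(M)$ has genus zero for $M\le4$. This proves (1).

If $M=4$, then $p=3$, $\varpi=1$ and $X$ is regular. The curve $C_{n/2}$ has intersection number $1$ with every other component, and these have self-intersection at most $-3$. So no further contraction is possible after that of $C_{n/2}$.

If $M\le3$, each of the $(-1)$-curves found above has the same multiplicity as the exceptional curve which it meets, by Proposition \ref{matrix}. It therefore meets no other component, and the contractions can be followed on the graphs.

For $M=3$, the label $3$ becomes $2$ and the process stops. For $M=2$, the label $2$ becomes $1$. Contracting that curve raises by $1$ the self-intersections of the remaining components, which were at most $-5$.

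For $M=1$ and even $n$, we successively contract $\wt C_{n/2}$, the third arm and the node. This lowers the two remaining labels from $q$ to $q-1$. When $q=4$, contracting $\wt C_{n/2\pm1}$ lowers them once more. For $M=1$, odd $n$ and $p=3$, the two labels $3$ become $2$. For $M=1$, odd $n$ and $p=2$, the two lower ends of (\ref{twonodes}) become contractible, and after their contraction the nodes have label $2$.

In each case all remaining components have self-intersection at most $-2$, so the resulting model is minimal.
\end{proof}

\begin{example}\label{genusone}
The curves of genus one provide a check. At $p=2$, Theorem \ref{minimal} gives the Kodaira types $\mathrm{IV}^*$, $\mathrm I_1^*$, $\mathrm I_3^*$ and $\mathrm{IV}$ for $N=20,24,32,36$. At $p=3$, it gives $\mathrm{IV}^*$ and $\mathrm{III}$ for $N=27,36$. These agree with the tables in \cite{Cremona}. The levels $20$, $27$ and $32$ involve the wild quotients by $\Z/2\Z$, $S_3$ and $A_4$, respectively.
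\end{example}

\section{Component groups}\label{components}

Let $\Lambda$ be the free abelian group on the components of $\wt X_k$, modulo the class of the whole fiber. Since $m_0=1$, this is a lattice, and the intersection form on it is negative definite. Raynaud's theorem \cite[9.6, Theorem 1]{BLR} identifies $\Phi_p(N)$ with $\Lambda^\vee/\Lambda$. Under this identification, a divisor of degree zero on the generic fiber specializes to the class of the vector of degrees, on the components of $\wt X_k$, of any extension of it to $\wt X$. Every element of $\Phi_p(N)$ arises in this way, because $W$ is strictly henselian.

\begin{theorem}\label{order}
For $p\in\{2,3\}$ and $n\ge2$, the order of $\Phi_p(N)$ is given by $(\ref{orderformula})$. In particular,
\[
\#\Phi_2(2^n)=2^{\lfloor(n-3)^2/2\rfloor}\qquad\text{and}\qquad\#\Phi_3(3^n)=3^{\lceil(n-2)^2/2\rceil}.
\]
\end{theorem}

\begin{proof}
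For $N=4,8$ both sides of (\ref{orderformula}) are $1$, so we may use Theorem \ref{resolution}. Let $\Delta$ be the absolute value of the discriminant of the form $L$ on $(\bigoplus_a\Z C_a)/\Z X_k$. Projecting $\Lambda$ orthogonally to the exceptional curves gives
\[
\#\Phi_p(N)=\varpi^n\Delta\prod_\xi\det Q_\xi .
\]
The product is $\kappa$, by Lemma \ref{count} and Theorem \ref{resolution}. It remains to compute $\Delta$. For the rest of the proof, products are taken with respect to $L$.

Put $\gamma=(p+1)/(p-1)$ and $r=\lfloor(n-1)/2\rfloor$. Define
\[
D_a=p^{-a}\sum_{i\le a}m_iC_i\quad(0\le a\le r),\qquad B_a=D_{a-1}-C_a\quad(1\le a\le r).
\]
Let $D_a'$ and $B_a'$ be their images under $C_i\mapsto C_{n-i}$. For $j\le a<i$, the entry $L_{ji}$ is independent of $j$. Hence $B_a\cdot C_i=0$ for $i>a$, and then $B_a\cdot X_k=0$ gives $B_a\cdot D_a=0$. It follows that the $B_a$ and $B_a'$ are orthogonal to one another, to $D_r$, and to $C_{n/2}$ when $n$ is even. We have $B_a\cdot C_a=\gamma p^{n-2a}$ and $D_a=C_a+B_a/p$, so
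\[
B_a^2=-\gamma p^{n-2a+1}.
\]
Also $D_r\cdot C_i=1$ for $i>r$, which gives $D_r^2=-p^{n-2r-1}$. For odd $n$ this is $-1$. For even $n$, the Gram determinant of $D_r$ and $C_{n/2}$ is $2p/(p-1)-1=\gamma$.

The passage from $(D_{a-1},C_a)$ to $(B_a,D_a)$ has determinant $1$. So the $B_a$, $B_a'$, $D_r$, $D_r'$, together with $C_{n/2}$ for even $n$, form a basis of covolume $1$ relative to $\bigoplus\Z C_a$. The coefficient of $D_r'$ in the primitive vector $X_k$ is $p^r$. Omitting $D_r'$ therefore leaves a basis of covolume $p^r$ in the quotient by $X_k$. We conclude that
\[
\Delta=\gamma^{n-1}p^{-2r}\prod_{a=1}^rp^{2(n-2a+1)}=\gamma^{n-1}p^{2r(n-r-1)}=\gamma^{n-1}p^{\lfloor(n-1)^2/2\rfloor}.\qedhere
\]
\end{proof}

\begin{remark}
Theorem \ref{resolution} and Proposition \ref{matrix} give the full intersection matrix of $\wt X_k$, and hence an explicit presentation of $\Phi_p(N)$. We do not give a closed formula for its elementary divisors.
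\end{remark}

We finally turn to the Hecke operators. In addition to Theorem \ref{resolution}, we use the known description for $n=1$ \cite[VI, 6.9]{DR}. In that case $\widehat{\mathcal O}_{X,\xi}\simeq W[[s,t]]/(st-p^{\#G_\xi})$, and the resolution is a chain joining $\wt C_0$ to $\wt C_1$.

\begin{theorem}\label{eisenstein}
For every $N\ge1$, every prime $p$ and every prime $\ell\nmid N$, the operator $T_\ell$ acts on $\Phi_p(N)$ as multiplication by $\ell+1$.
\end{theorem}

\begin{proof}
The group is trivial if $p\nmid N$, and the case $p\ge5$ is the main theorem of \cite{EdEis}. So let $p\in\{2,3\}$ and $n\ge1$. Put $X'=X_0(N\ell)_W$, and denote the components of its closed fiber by $C_a'$. Let $\alpha:X'\to X$ be the map forgetting the subgroup of order $\ell$, and let $\beta=\alpha\circ w_\ell$, where $w_\ell$ is the Atkin--Lehner involution. Both maps are finite, and $T_\ell=\beta_*\alpha^*$.

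For a Weil divisor $D$ on $X$, write $\cl_\xi(D)$ for its class in $\Phi(A^{G_\xi})$. Set $D'=\beta_*\alpha^*D-(\ell+1)D$. We will show that
\begin{equation}\label{goal}
D'\cdot C_a=0\ \text{ for all }a,\qquad\cl_\xi(D')=0\ \text{ for all supersingular }\xi .
\end{equation}
Then the Mumford pullback of $D'$ to $\wt X$ is an integral divisor of degree zero on every component of $\wt X_k$. Taking for $D$ the closure of a divisor of degree zero on the generic fiber, we obtain the theorem.

The maps $\alpha$ and $\beta$ are \'etale of degree $\ell+1$ over the generic point of $C_a$, and $C_a'$ is the only component above $C_a$ for either map. Hence $\beta^*C_a=C_a'$ and $\alpha_*C_a'=(\ell+1)C_a$. The projection formula gives the first half of (\ref{goal}).

For the second half we use Lemma \ref{localgroups}. Let $\xi'$ be a supersingular point of $X'$, given by cyclic subgroups $\Sigma_M$ and $\Sigma_\ell$ of $E$. Put $\xi=\alpha(\xi')$, $G=G_\xi$ and $H=G_{\xi'}\subset G$. On completed local rings, $\alpha$ is the natural map
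\[
\pi:\Spec A^H\to\Spec A^G .
\]
The point $\xi'$ contributes the term $\beta_*\pi^*\cl_\xi(D)$ to the class of $\beta_*\alpha^*D$ at $\beta(\xi')$. We claim that this term equals $[G:H]\cl_\xi(D)$, in the direct sum of the local groups. The claim suffices, because the indices $[G:H]$ for the points $\xi'$ over a given $\xi$ add up to $\ell+1$.

If $H=1$, then $\pi^*$ is zero because $A$ is regular. So the term vanishes, and so does $[G:H]\cl_\xi(D)=\pi_*\pi^*\cl_\xi(D)$.

Suppose that $H\ne1$. Since $M\ell>1$, Lemma \ref{count} shows that $H$ has order $2$ or $3$. The associated ring $\mathcal O\simeq\Z[\sqrt{-1}]$ or $\Z[\omega]$ preserves $\Sigma_M$ and $\Sigma_\ell$. As $\mathcal O$ is principal, $\Sigma_\ell$ is the kernel of an element $\tau\in\mathcal O$ of norm $\ell$, and $\tau(\Sigma_M)=\Sigma_M$. Hence $w_\ell(\xi')$ is given by $(E,\Sigma_M,\ker\ov\tau)$. This point lies over $\xi$. Its stabilizer contains $H$, so it equals $H$ by Lemma \ref{count}. Thus $\beta(\xi')=\xi$, and on completed local rings $\beta=\pi\circ\iota$, where $\iota$ is the automorphism of $\Spec A^H$ induced by $w_\ell$.

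Since $w_\ell$ preserves $C_0'$ and $C_n'$, the automorphism of the resolution graph induced by $\iota$ fixes the vertices marked $-$ and $+$. For $H$ of order $2$ or $3$, the graphs in Theorem \ref{resolution} have no nontrivial automorphism with this property. Neither do the chains which occur for $n=1$. By Lemma \ref{localgroups}, $\iota$ acts trivially on $\Phi(A^H)$. Therefore $\beta_*\pi^*=\pi_*\pi^*=[G:H]$, which proves the claim.
\end{proof}

\end{document}
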